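# Random graph colourings shatter at the reconstruction threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cavity method predicts that the proper $q$-colourings of a sparse random graph break into exponentially many separated clusters exactly at the reconstruction threshold of the Poisson tree. This was known only to leading order as $q\to\infty$. We prove it, below condensation, for every $q\ge3$, and also for the antiferromagnetic Potts model at every temperature.

## 1. The result

Fix $q\ge3$ and $\beta\in(0,\infty]$, and put
$$\psi(a,b)=1-\lambda\,(q\mathbf 1_{a=b}-1),\qquad \lambda=\frac{1-e^{-\beta}}{q-1+e^{-\beta}}\in\Big(0,\frac1{q-1}\Big].$$
For a graph $G$ on $[n]$ and a colouring $x\in[q]^n$, let
$$w_G(x)=q^{-n}\prod_{uv\in G}\psi(x_u,x_v),\qquad Z_G=\sum_xw_G(x),\qquad \mu_G=w_G/Z_G .$$
Then $\mu_G$ is the Potts antiferromagnet. For $\beta=\infty$ it is uniform on proper colourings. We take $G=G(n,M)$ with $M=dn/2+o(n)$, which also covers $G(n,d/n)$.

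Two thresholds appear.

* Colour the root of a Poisson($s$) Galton–Watson tree uniformly, and propagate colours by the matrix $\psi/q$. *Reconstruction* holds if, given the tree, the posterior of the root given the colours at depth $r$ does not tend to uniform as $r\to\infty$. Let $d_{\rm rec}$ be the infimum of such $s$.
* The *condensation threshold* $d_{\rm cond}$ is the supremum of those $d$ for which $n^{-1}\log Z_{G(n,\lfloor dn/2\rfloor)}\to0$ in probability. It is determined in [8].

For colourings, $d_{\rm rec}\sim q\log q$ [18] and $d_{\rm cond}\sim2q\log q$ [5].

**Definition.** A probability measure $\mu$ on $[q]^n$ is *$c$-shattered* if there are disjoint sets, called clusters, such that:

* **(S1)** together they have mass at least $1-e^{-cn}$;
* **(S2)** each has mass at most $e^{-cn}$;
* **(S3)** distinct clusters are at Hamming distance at least $cn$;
* **(S4)** each lies in a Hamming ball of radius $(1-1/q-c)n$.

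**Theorem 1.** *Let $q\ge3$, $\beta\in(0,\infty]$ and $0<d<d_{\rm cond}$.*

*(a) If $d>d_{\rm rec}$, then for some $c>0$, with high probability $\mu_G$ is $c$-shattered.*

*(b) If $d<d_{\rm rec}$, then for every $c>0$, with high probability $\mu_G$ is not $c$-shattered.*

Part (a) is the main result. Part (b) is a short argument in the spirit of [15]. By (S1), (S3) and a union bound, part (a) has a dynamical consequence. Any stationary Markov chain for $\mu_G$ that changes fewer than $cn$ colours per step stays in its initial cluster for $e^{cn/2}$ steps, except with probability $2e^{-cn/2}$.

### Previous work

The identification of clustering with reconstruction was predicted in [10, 11, 22]. It is stated as a conjecture in [18, 19].

Achlioptas and Coja-Oghlan [1] proved shattering of colourings for $(1+o_q(1))q\log q\le d\le(2-o_q(1))q\log q$. Montanari, Restrepo and Tetali [14] obtained leading-order results for a class of constraint satisfaction problems. Molloy [12] located the freezing threshold for large $q$, which is $q(\log q+\log\log q+1+o_q(1))$. Sly and Zhang [19] showed that $d_{\rm rec}$ is smaller than this by $\Omega(q)$, and noted that the conjecture would give a clustered phase below freezing. Theorem 1 establishes that phase. For results on the other side of the threshold, see [3, 9].

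Recent results for related models also stop short of the exact threshold. For $k$-SAT with large $k$, at density $\frac{2^k}k(\log k+\log\log k+\gamma)$, Wang, Yin, Yu and Zhang [21] locate reconstruction at $\gamma\approx0.871$. They prove shattering from $\gamma\approx0.961$ and leave the gap open. For positive-temperature $k$-XORSAT, [23] comes within a factor $1+o_k(1)$ of the predicted threshold.

Theorem 1 needs neither large $q$ nor frozen variables. We do not claim the energy barriers that [1, 21] obtain in their ranges, nor connectivity below $d_{\rm rec}$. For small $q$ the interval in (a) may be empty.

### Method

We use the key idea of El Alaoui, Montanari and Sellke [2] for spherical spin glasses, which builds on the planting of [1]. One studies the Franz–Parisi potential, that is, the weight at a given distance from a planted sample. One finds an annulus exponentially lighter than the ball inside it, and transfers this to the Gibbs measure by contiguity at exponential scale.

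In [2] the potential is computed from the Parisi formula. We do not compute it. Instead we measure the distance between colourings through their reconstruction beliefs. Within squared distance $D$, we show that the potential exceeds its central value by at most
$$\varphi(D)=D/\log^{5/4}(1/D).$$
Adding fresh edges lowers the potential at squared distance $D$ at a rate of order $D$. Since $\sum_i2^i\varphi(2^{-i})<\infty$, an arbitrarily small density of fresh edges creates a barrier.

## 2. Planting and typical colourings

Let $\mathcal S$ be the simplex of laws on $[q]$ and $\omega$ the uniform law. We identify colours with the vertices of $\mathcal S$, and extend functions of two colours bilinearly. Thus
$$\psi(h,h')=1-\lambda q\langle h-\omega,h'-\omega\rangle,\qquad\text{so}\qquad\psi(h,h)\le1.\tag{1}$$
For an array $b=(b_v)_{v\le n}$, put $\|b\|^2=n^{-1}\sum_v|b_v|^2$. We write $\operatorname{avg}$ for the average over $(u,v)\in[n]^2$.

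Under the null law $\mathbb P$, the edges are independent uniform elements of $[n]^2$. The graph is simple with probability bounded away from zero, and conditionally on this it is $G(n,M)$.

The *planted measure* is $\mathbb Q(x,G)=w_G(x)\mathbb P(G)$. Under it $x$ is uniform, and the edges are independent with weights $\psi(x_u,x_v)/n^2$. By (1), these weights have total mass $z(x)\le1$. An event is *negligible* if its $\mathbb Q$-mass is $e^{-\Omega(n)}$. It remains negligible when edges are added.

A *typical set* consists of all pairs $(x,G)$ whose empirical law of coloured depth-$R$ neighbourhoods is within total variation distance $\eta$ of the tree law, for some fixed $R$ and $\eta>0$. When the edge list is split into finitely many blocks, edges are marked by their block. With $G$ understood, we regard a typical set as a set of colourings.

The complement of a typical set is negligible. Indeed, normalising the edge laws only increases $\mathbb Q$, and $x$ is nearly balanced outside a negligible set. Changing one edge changes the number of vertices with a given neighbourhood by $O(1)$, so McDiarmid's inequality applies.

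The total degree is fixed, so degrees become uniformly integrable as the typical set shrinks. Hence vertex averages of local functions bounded by $C(1+\deg v)$ approach their tree expectations.

## 3. A stable window on the tree

Describe an observation of a uniform colour by the law $\pi$ of its posterior. Write $\pi'\preceq\pi$ if $\pi'$ is obtained from $\pi$ by further random processing. Let $\mathcal I(\pi)=\int\mathrm{KL}(h\|\omega)\,d\pi$. If $\pi'\preceq\pi$, the two posteriors form a martingale pair, and Pinsker's inequality gives
$$\mathbb E|h-h'|^2\le2\big(\mathcal I(\pi)-\mathcal I(\pi')\big).\tag{2}$$

Let $F_{s,\lambda}\pi$ be the law of the root's posterior when its Poisson($s$) children are observed through $\pi$. This map is monotone in $s$ and $\pi$, and jointly weakly continuous.

Let $\pi_{s,\lambda}$ be the law of the root's posterior given the tree and the tail $\sigma$-field of the colours. It is the decreasing limit of the iterates of $F_{s,\lambda}$ from the perfect observation. It is a permutation-invariant fixed point, and reconstruction means that it is nontrivial.

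**Proposition 2.** *Suppose $d>d_{\rm rec}$ for the parameter $\lambda_0$. There are $\lambda\in(0,\lambda_0)$, $s_0<s_1<d$ and $\ell\ge1$ with the following properties. On $[s_0,s_1]$, the law $\pi_s=\pi_{s,\lambda}$ is nontrivial and continuous in $s$. For each such $s$, $F_{s,\lambda}^{k\ell}\pi'\to\pi_s$ as $k\to\infty$, whenever $\pi'\preceq\pi_s$ is close enough to $\pi_s$.*

*Proof.* **Step 1: removing frozen vertices.** We find $\lambda_1\le\lambda_0$ and an interval of $s$ below $d$ on which $\pi_{s,\lambda_1}$ is nontrivial and carried by the interior of $\mathcal S$. Posteriors are interior whenever $\psi>0$. So $\lambda_1=\lambda_0$ works unless $\lambda_0=1/(q-1)$ and $\pi_{s,\lambda_0}$ charges the boundary for some $s<d$.

In that case, a zero coordinate requires a child whose posterior is a point mass. The probability $y$ of a point mass is therefore positive. It satisfies $y=f_s(y)$, where $f_s(y)=(1-e^{-sy/(q-1)})^{q-1}$.

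Fix $s'\in(s,d)$ and let $f=f_{s'}$. Then $f(y)>y$. On a small interval around $y$, the iterates $f^L$ converge uniformly to a constant lying above that interval. The mean value theorem gives $L$ and $y_0$ with
$$f^L(y_0)-(f^L)'(y_0)>y_0 .$$

Let each vertex at depth $L$ independently report its colour with probability $y_0$, a uniform wrong colour with probability $\eta$, and nothing otherwise. Propagate upwards: a vertex declares $a$ if the colours declared by its children are exactly $[q]\setminus\{a\}$. Output the root's declaration only if it survives the erasure of any single report.

For proper colourings and $\eta=0$, Russo's formula shows that the output is correct with probability at least $f^L(y_0)-y_0(f^L)'(y_0)>y_0$. Now choose $\lambda_1$ so that an edge is monochromatic with probability $\eta^2$. A wrong output needs two wrong reports or a monochromatic edge, so it has probability $O(\eta^2)$. For small $\eta$, a correct output has probability at least $y_0+c$.

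By erasing outputs and inserting uniform colours, we can therefore turn the output into a report of exactly the original kind. Iterating proves reconstruction for $\lambda_1$ at $s'$, and hence on $(s',d)$.

**Step 2: influences decay.** Fix $s$ in this interval at which the monotone function $\mathcal I(\pi_{s,\lambda_1})$ is differentiable. For $v$ at depth $\ell$, let $Y_v$ be the tail of its subtree. Let $O_v$ consist of the $Y_u$ for all other $u$ at depth $\ell$. Given the tree and $O_v$, let $K_v$ be the channel from the colour $\sigma_v$ to the root colour $\sigma_o$.

Let $\gamma(K)$ be the largest squared Hellinger distance $\sum(\sqrt p-\sqrt{p'})^2$ between two rows of $K$. We use the fact that $K$ contracts relative entropy by a factor at most $\gamma(K)$ [16]. Put
$$\kappa_\ell=\mathbb E\sum_{|v|=\ell}\gamma(K_v),\qquad B_\ell=\mathbb E\sum_{|v|=\ell}I(\sigma_o;Y_v\mid O_v).$$

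Retain each edge in the first $L$ levels with probability $t$. The remaining tail information about the root is at least $\mathcal I(\pi_{ts,\lambda_1})$, with equality at $t=1$. Differentiating at $t=1$ gives $\sum_{\ell\le L}B_\ell\le s\,\partial_s\mathcal I(\pi_{s,\lambda_1})$. Hence $B_\ell\to0$.

Suppose that for some value of $O_v$, each colour of $v$ has conditional probability at least $\alpha'>0$. Conditionally on this value,
$$I(\sigma_o;Y_v)\ge c\,I(\sigma_o;\sigma_v)\ge c'\gamma(K_v),\tag{3}$$
with constants depending on $\alpha'$. For the first inequality, nontriviality and symmetry make the linear map from the law of $\sigma_v$ to that of $Y_v$ injective; now apply Pinsker's inequality. The second holds because relative entropy dominates squared Hellinger distance.

An expected sum over depth $\ell$ equals $s^\ell$ times an expectation along a path $v_0,\dots,v_\ell$. Each $v_k$ with $k<\ell$ carries a side observation $S_k$ of law $\pi_{s,\lambda_1}$. Call $S_k$ *bad* if its posterior has a coordinate below $\alpha$. By colour symmetry, this event is independent of $S_0,\dots,S_{k-1}$. Choose $\alpha>0$ so that its probability is at most $1/(2s)$.

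After any step of the matrix $\psi/q$, at least two colours have probability at least $1/(2q)$; here we use $q\ge3$. So if $S_{k-1}$ is not bad, two colours of $v_{k-1}$ have posterior probability at least $\alpha/(2q)$. Every colour of $v_k$ then has probability at least $\alpha/(2q^2)$, and (3) applies at $v_k$.

Also $\gamma(K_{v_\ell})\le\gamma(K_{v_k})$, because the first channel factors through the second. Splitting according to the last observation that is not bad gives
$$\kappa_\ell\le C\sum_{k=1}^\ell2^{k-\ell}B_k+2^{1-\ell}\longrightarrow0 .$$

**Step 3: contraction.** Fix $\ell$ with $\kappa_\ell<1/(4q)$. We claim that
$$\mathcal I(F^\ell\pi)-\mathcal I(F^\ell\pi')\le\tfrac12\big(\mathcal I(\pi)-\mathcal I(\pi')\big)\tag{4}$$
for all parameters near $(s,\lambda_1)$ and all $\pi'\preceq\pi$ in a fixed neighbourhood of $\pi_{s,\lambda_1}$.

Upgrade the leaf observations from $Y'_v\sim\pi'$ to $Y_v\sim\pi$ one at a time. Given the other observations, the information gained about the root is at most $\gamma(K_v)\,I(\sigma_v;Y_v\mid Y'_v)$.

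Under any prior on $\sigma_v$, the last factor is at most $q(\mathcal I(\pi)-\mathcal I(\pi'))$. To see this, write it as a minimum over reference laws for $Y_v$ given $Y'_v$, and use the minimiser for the uniform prior.

Finally, $\gamma(K_v)$ is bounded, and it is continuous wherever the other posteriors are interior. Its expected sum is therefore close to $\kappa_\ell$. This proves (4).

**Step 4: perturbation.** Iterate $F^\ell$ from the perfect observation. For a large fixed $k$ and parameters close to $(s,\lambda_1)$, the iterates $k$ and $k+1$ are both close to $\pi_{s,\lambda_1}$. By (2) and (4), the later increments decay geometrically, and the iterates stay in the neighbourhood.

So the tail law is continuous at $(s,\lambda_1)$. Consequently (4) holds around the tail law at all nearby parameters, and the same argument gives continuity there. Attraction follows from (2) and (4). Take $\lambda$ slightly below $\lambda_1$ and a short interval around $s$. ∎

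## 4. Beliefs and the Bethe functional

Until Section 8 we use the parameters of Proposition 2. Thus $\psi>0$ and $s\in[s_0,s_1]$. Let $\Gamma_s$ consist of the first $\lfloor sn/2\rfloor$ edges.

Fix a radius $r$. The *belief* $m_s(x)_v\in\mathcal S$ is the conditional law of the colour of $v$ in $\Gamma_s$, given the colours $x$ at distance $r$ from $v$. We set it to $\omega$ if that ball is not a tree. Always
$$m_s(x)_v(a)\ge e^{-C(1+\deg v)}.\tag{5}$$
Define the pseudometric $\operatorname{dist}_s(x,y)=\min_\Pi\|m_s(x)-\Pi m_s(y)\|$, where $\Pi$ runs over colour permutations.

**Convention.** All other parameters are chosen first. Then $r$ is taken large, then the typical sets small, and finally $n$ large. The phrase "for typical $x$" and the symbols $o(1)$, $o(n)$ refer to this order.

For $b,b'\in\mathcal S$, let
$$J(b,b')=\max_\gamma\big\{\mathbb E_\gamma\log\psi-\mathrm{KL}(\gamma\|b\otimes b')\big\},$$
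where $\gamma$ runs over couplings of $b$ and $b'$. The maximiser is $b(a)b'(a')\psi(a,a')e^{-f(a)-g(a')}$, where $e^f=\psi(b'e^{-g})$ and $e^g=\psi(be^{-f})$.

By Birkhoff's contraction theorem, this system is a uniform strict contraction modulo constants. By the implicit function theorem, $f$, $g$ and $J$ are smooth up to the boundary of $\mathcal S^2$, once we fix $\sum_af(a)=0$. We have $J=\langle b,f\rangle+\langle b',g\rangle$ and $\nabla_bJ=f$. All gradients are taken tangent to $\mathcal S$. The *Bethe functional* is
$$\mathcal B(b)=-\sum_v\mathrm{KL}(b_v\|\omega)+\sum_{uv\in\Gamma_s}J(b_u,b_v).$$

On the tree, let $h_{u\to v}$ be the tail posterior of $u$ after deleting the edge $uv$. Put
$$Z_v=q^{-1}\sum_a\prod_{u\sim v}(\psi h_{u\to v})(a),\qquad Z_{uv}=\psi(h_{u\to v},h_{v\to u}).$$
The tail posterior of $v$ is $m_v=\prod_u\psi h_{u\to v}/(qZ_v)$. Substitution in the equations for $f$ and $g$ shows that
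$$e^{f(m_v,m_u)}\propto\psi h_{u\to v}.\tag{6}$$
It also gives $J(m_u,m_v)=\langle m_u,\log\psi h_{v\to u}\rangle+\langle m_v,\log\psi h_{u\to v}\rangle-\log Z_{uv}$.

Thus the gradient vanishes at the tail posteriors. By martingale convergence and (5), typical $x$ satisfy
$$\mathcal B(m_s(x))=n\Phi_s+o(n),\qquad\sum_v|\nabla_v\mathcal B(m_s(x))|=o(n),\tag{7}$$
where $E_s=\mathbb E\log Z_{uv}\ge0$ and $\Phi_s=\mathbb E\log Z_v-\frac s2E_s$.

**Lemma 3.** *Let $t_j=s_0+j\tau\le s_1$ and $\Psi_j=\Phi_{s_0}+\frac\tau2\sum_{i<j}E_{t_i}$. Then $\max_j|\Psi_j-\Phi_{t_j}|\to0$ as $\tau\to0$.*

*Proof.* Put $[\pi,\pi']=\iint\psi(h,h')\log\psi(h,h')\,d\pi\,d\pi'$, so that $E_s=[\pi_s,\pi_s]$. Let $V(\nu)=\mathbb E[Z_v\log Z_v]$ when the incoming messages form a Poisson process of intensity $\nu$. Size-biasing gives $\Phi_s=V(s\pi_s)-\frac s2E_s$.

Along intensities with uniform barycentre, adding one Poisson point shows that $dV=[F\nu,d\nu]$. Here $F\nu$ is the corresponding law of the root's posterior.

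Take $s'=s+\tau$, $\pi=\pi_s$, $\pi'=\pi_{s'}$ and $\eta=\int|h|^2d(\pi'-\pi)$. On the segment from $s\pi$ to $s'\pi'$ we have $\pi\preceq F\nu\preceq\pi'$. Taylor expansion along the martingale couplings gives
$$[F\nu-\pi,\pi']=O(\eta),\qquad[F\nu-\pi,\pi'-\pi]=O(\eta^2).$$
Hence $\Phi_{s'}-\Phi_s=\frac\tau2E_s+O(\eta^2+\eta\tau)$. Over the grid, the increments $\eta$ sum to at most $1$, and their maximum tends to $0$ by continuity. ∎

**Lemma 4 (resampling).** *For $\varepsilon>0$ there are $c_\varepsilon>0$, independent of $s$, and a kernel $\mathsf P$ reversible for $w_{\Gamma_s}$, such that for typical $x$ and $X\sim\mathsf P(x,\cdot)$ the following hold.*

*(a) For any functions $A_{uv}:[q]^2\to[-1,1]$, with probability at least $1-e^{-c_\varepsilon n}$,*
$$\big|\operatorname{avg}A_{uv}(X_u,X_v)-\operatorname{avg}A_{uv}(m_s(x)_u,m_s(x)_v)\big|\le\varepsilon .$$

*(b) Fix a typical set $\mathcal T$. If $x$ lies in a sufficiently small typical set, then with probability at least $1/2$ we have $X\in\mathcal T$ and $\|m_t(X)-m_t(x)\|=o(1)$ for $t\in\{s_0,s\}$.*

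*Proof.* Give the vertices independent uniform labels. Resample the colours on the independent set of local maxima from their conditional laws. Let $\mathsf P$ consist of $T$ such rounds.

On the tree, one round is an average of orthogonal projections in $L^2$. Its powers therefore converge to the projection onto its fixed space. A fixed function is invariant under finite recolourings, since $\psi>0$, and so is tail measurable. Conversely, tail functions are fixed, by Kolmogorov's zero–one law for the conditionally independent resampled colours.

Hence $\mathbb E|\mathsf P\sigma_o-m_o|^2=\mathbb E|\mathsf P\sigma_o|^2-\mathbb E|m_o|^2$ decreases to $0$ as $T\to\infty$. It is continuous in $s$, so the convergence is uniform by Dini's theorem.

For large $T$, the mean of the difference in (a) is thus at most $\varepsilon/4$ in absolute value. Discard the vertices whose $(T+1)$-ball contains a degree above a large constant. This changes the average by at most $\varepsilon/8$. The randomness at one vertex now affects the average by $O(1/n)$, and McDiarmid's inequality proves (a).

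In the same way, the local statistics of $(x,X)$ concentrate near their tree values. On the tree, resampling preserves the law and all tail functions. This proves (b). ∎

**Lemma 5.** *For $\delta>0$ there is $D_*>0$, independent of $s$, such that for typical $x,y$, the bound $\operatorname{dist}_s(x,y)^2\le D_*$ implies $\operatorname{dist}_{s_0}(x,y)<\delta$.*

*Proof.* Choose $\ell$ so that, on the time-$s_0$ tree, the depth-$\ell$ posterior is within $\delta/4$ of the tail posterior in $L^2$. Let $\tilde m$ be the posterior given the time-$s$ tails below the depth-$\ell$ vertices of that tree.

This observation is a garbling of the depth-$\ell$ colours, and it determines the time-$s_0$ tail posterior. So $\tilde m$ is also within $\delta/4$ of that posterior.

By (6), $\tilde m$ is a Lipschitz function of the time-$s$ beliefs in the depth-$\ell$ ball, with a constant depending only on the ball. Evaluate this function on $m_s(x)$ and $\Pi m_s(y)$. Discard a fraction at most $\delta^2/100$ of vertices, those whose balls contain cycles or large degrees. We obtain
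$$\operatorname{dist}_{s_0}(x,y)\le\delta/2+(\delta^2/50+C_\delta D_*)^{1/2}+o(1).\qquad∎$$

Write $p_x(u,v)=\psi(m_s(x)_u,m_s(x)_v)$. The next lemma says that a fresh edge distinguishes different beliefs.

**Lemma 6.** *After decreasing $s_1>s_0$, there is $c_1>0$ such that for typical $x,y$,*
$$\operatorname{avg}\sqrt{p_xp_y}\le1-c_1\operatorname{dist}_s(x,y)^2+o(1).$$

*Proof.* By (1), $\operatorname{avg}p_x$ and $\operatorname{avg}p_y$ are at most $1$. So the left side is at most $1-c\operatorname{avg}(p_x-p_y)^2$.

Put $b=m_s(x)-\omega$ and $b'=m_s(y)-\omega$. By symmetry, both have empirical second-moment matrix $\alpha\,\mathrm{Id}+o(1)$ on the space of zero-sum vectors, with $\alpha\ge c$. Let $a_i\le\alpha+o(1)$ be the singular values of $n^{-1}\sum_vb_vb_v'^{\top}$. Up to $o(1)$,
$$\frac{\operatorname{avg}(p_x-p_y)^2}{(\lambda q)^2}=2\sum_i(\alpha^2-a_i^2)\ge2\alpha\sum_i(\alpha-a_i)=\alpha\min_O\|b-Ob'\|^2,$$
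where $O$ runs over orthogonal maps of that space. It remains to replace $O$ by a permutation.

Let $\bar\pi_s$ be $\pi_s$ centred at $\omega$. The support of $\pi_s$ contains the vertices of $\mathcal S$, because a root with many children is almost determined. These are exactly the points of $\mathcal S$ farthest from $\omega$. So only colour permutations preserve $\bar\pi_s$.

In particular, no nonzero infinitesimal rotation annihilates all polynomial moments of $\bar\pi_{s_0}$. Finitely many moments of $O\bar\pi_{s_0}$ therefore define an immersion at $O=\mathrm{Id}$. By symmetry, compactness and continuity in $s$, for $s$ near $s_0$ the Wasserstein distance satisfies
$$W_2(\bar\pi_s,O\bar\pi_s)\ge c\min_\Pi\|O-\Pi\|\quad\text{for all }O.$$
The left side is at most $\|b-Ob'\|+o(1)$. Hence $\operatorname{dist}_s(x,y)\le C\|b-Ob'\|+o(1)$. ∎

## 5. The weight near a planted colouring

We write $w$ for $w_{\Gamma_s}$ and $m$ for $m_s$. The count below is of the type used in [4, 6]. Its exponent $-\Phi_s$ is the complexity of [11].

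**Proposition 7.** *Fix $s$ and $\varepsilon,\zeta>0$. For large $r$ and every typical set $\mathcal T$, outside a negligible set of $(\sigma,\Gamma_s)$,*
$$w\{x\in\mathcal T:\|m(x)-m(\sigma)\|\le\zeta\}\ge e^{n(\Phi_s-\varepsilon)}.$$

*Proof.* We may shrink $\mathcal T$. Take a finite partition of $\mathcal S$ with $\pi_s$-null boundaries, fine enough for the attraction in Proposition 2.

On the tree, let $W^0_{u\to v}$ be the cell of $h_{u\to v}$. Let $W^{i+1}_{u\to v}$ be the multiset $\{W^i_{t\to u}:t\sim u,\ t\ne v\}$, replaced by a dummy symbol if it has more than $\Delta$ elements. The *label* $W=(W^0,\dots,W^K)$ takes finitely many values. Let $\rho$ be its law.

Without truncation, the posterior given $W^K$ is obtained by applying $F^K$ to the quantised observation. Take $K$ to be a large multiple of $\ell$, and then take $\Delta$ large. By Proposition 2 and (2), both $\mathbb E[h\mid W^K]$ and $\hat h=\mathbb E[h\mid W]$ are arbitrarily close to $h$ in $L^2$. This has two consequences.

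1. The outgoing labels at a vertex are determined by its incoming labels, except for an error in the coordinate $W^0$. That error has arbitrarily small probability, and the alphabet of $W^0$ is fixed.
2. Replacing $h$ by $\hat h$ changes $m_v$ by less than $\zeta/3$ in $L^2$, and changes $\Phi_s$ by less than $\varepsilon/8$. Write $\hat Z_v$ and $\hat Z_{uv}$ for the modified normalisers.

On a finite graph, define labels from $x$ in the same way, using depth-$r$ messages. Replace labels outside the support of $\rho$ by a default label. We bound the $\mathbb P$-expected number of distinct labellings produced by typical $x$. Condition on the degrees, so that the graph is a uniform matching of half-edges. Let $H$ denote entropy.

At each vertex, $\hat Z_v\prod_u\rho(W_{u\to v})$ is a probability distribution on the incoming labels. For a typical labelling, the product of these probabilities over all vertices is
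$$\exp\{-n(sH(\rho)-\mathbb E\log\hat Z_v)+o(n)\}.$$
Its reciprocal bounds the number of typical assignments of incoming labels. By consequence 1, each assignment has at most $e^{\varepsilon n/8}$ typical completions by outgoing labels.

The matching must join half-edges labelled $(a,a')$ to half-edges labelled $(a',a)$. These pairs have empirical law close to $\rho(a)\rho(a')\hat Z_{uv}$. By Stirling's formula, the matching is compatible with probability at most
$$\exp\{-\tfrac{sn}2(2H(\rho)-\mathbb E\log\hat Z_{uv})+o(n)\}.$$
The expected number of labellings is therefore at most $e^{n(-\Phi_s+\varepsilon/2)}$.

Partition $\mathcal T$ according to the labelling. The classes of weight below $e^{n(\Phi_s-\varepsilon)}$ have total $\mathbb Q$-mass at most $e^{-\varepsilon n/2}$. By consequence 2, beliefs within one class differ by at most $\zeta$. ∎

## 6. An upper bound on the Franz–Parisi potential

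**Proposition 8.** *The following holds for all sufficiently small $D>0$, with a threshold independent of $s$. For large $r$ and a small enough typical set $\mathcal T$, outside a negligible set of graphs, every $b^*\in\mathcal S^n$ satisfies*
$$w\{x\in\mathcal T:\|m(x)-b^*\|^2\le D\}\le e^{n(\Phi_s+\varphi(D))}.$$

We first bound the weight by a Bethe value, and then show that $\mathcal B$ is nearly flat. The first step uses many replicas to pay for a union bound. This idea comes from the generalised TAP approach [7, 20].

**Lemma 9.** *Fix $\varepsilon>0$. Outside a negligible set of graphs, the following holds. Let $\rho$ be any law on $[q]^n$, with marginals $\nu$, such that $\rho\le w/W$ and $\operatorname{avg}I_\rho(y_u;y_v)\le n^{-1/3}$. Then $\log W\le\mathcal B(\nu)+\varepsilon n$.*

*Proof.* Fix a small $\eta>0$. Round each $\nu_v$ to a point $\bar\nu_v\ge(1-\eta)\nu_v$ in a fixed finite subset of the interior of $\mathcal S$. Let $f_{uv},g_{uv}$ be the potentials of $(\bar\nu_u,\bar\nu_v)$, and put
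$$A_{uv}(a,a')=\psi(a,a')e^{-f_{uv}(a)-g_{uv}(a')}.$$
Then $A_{uv}(\bar\nu_u,\bar\nu_v)=1$. Call $(y^1,\dots,y^k)$ *admissible* if $\operatorname{avg}\prod_jA_{uv}(y^j_u,y^j_v)\le10e^{3\eta k}$. Define
$$U(\bar\nu)=\sum_{\text{admissible}}\ \prod_{j=1}^k\Big(\prod_v\bar\nu_v(y^j_v)\prod_{uv\in\Gamma_s}A_{uv}(y^j_u,y^j_v)\Big).$$
Its $\mathbb P$-expectation is at most $(10e^{3\eta k})^{sn/2}$. The graph marginal of $\mathbb Q$ is at most $e^{Cn}\mathbb P$. So, outside a negligible set, Markov's inequality and a union bound give $U(\bar\nu)\le e^{C_\eta n+C\eta kn}$ for all rounded arrays.

Each factor in parentheses equals $w(y^j)e^{\xi(y^j)}$, where
$$\xi(y)=\sum_v\log(q\bar\nu_v(y_v))-\sum_{uv\in\Gamma_s}\big(f_{uv}(y_u)+g_{uv}(y_v)\big).$$
Here $|\xi|\le C_\eta n$ and $\mathbb E_\rho\xi\ge-\mathcal B(\nu)-C\eta n$.

Draw the $y^j$ independently from $\rho$. By approximate pairwise independence and Markov's inequality, they are admissible with probability at least $0.8$. By Chebyshev's inequality, $\sum_j\xi(y^j)\ge k\mathbb E_\rho\xi-C_\eta\sqrt k\,n$ with probability at least $0.9$. Since $w\ge W\rho$,
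$$U(\bar\nu)\ge\tfrac12W^k\exp\{-k\mathcal B(\nu)-C\eta kn-C_\eta\sqrt k\,n\}.$$
Compare the two bounds, taking $\eta$ small and then $k$ large. ∎

**Lemma 10.** *Let $k\ge10$. Suppose a graph has no cycle of length at most $k+2$, and any $j\ge1$ of its vertices span fewer than $(1+\frac1{5k})j$ edges. Then there are angles $\theta_v\in\mathbb R/2\pi\mathbb Z$, differing by at most $C/k$ along edges, such that every cycle contains a zero of $\cos\theta$ and a zero of $\sin\theta$.*

*Proof.* We induct on the number of vertices. A vertex of degree at most $1$ can be deleted, and then given its neighbour's angle if it has one.

Otherwise there is a path of $k$ vertices of degree $2$. This is clear if some component is a cycle. If not, take a component with $j$ vertices and $j+t$ edges, where $1\le t<j/(5k)$. It has at most $2t$ branch vertices, joined by at most $3t$ paths. One of these paths has at least $(j-2t)/(3t)\ge k$ interior vertices.

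Delete the $k$ vertices and apply induction. Then extend the angles along the path, passing through both $0$ and $\pi/2$. A cycle that meets the path contains all of it. ∎

**Lemma 11 (flatness).** *For small $D$, outside a negligible set of graphs, the following holds. Let $b=m(x)$, where $x$ is a random typical colouring and $\|b-b^*\|^2\le D$ always. Then $\nu=\mathbb Eb$ satisfies $\mathcal B(\nu)\le n(\Phi_s+\varphi(D)/2)$.*

*Proof.* Put $L=\log(1/D)$, $k=\lfloor L/(10\log L)\rfloor$ and $\Delta=\lfloor c_0L\rfloor$. Call a vertex *low* if its degree is at most $\Delta$.

By (5), derivatives of order at most three of the entropy term at a low vertex are at most $e^{C\Delta}$, on all segments used below. Derivatives of $J$ are bounded. Choose $c_0\le1$ so small that the factors $e^{C\Delta}$ below are at most $D^{-1/20}$. By typicality and the Poisson tail, the sum of $1+\deg v$ over the other vertices is at most $D^3n$.

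Expand $\nabla_v\mathcal B(b)$ around $\nu$ and take expectations. The linear term vanishes. Since $\|b-\nu\|^2\le4D$, (7) gives
$$\sum_{v\text{ low}}|\nabla_v\mathcal B(\nu)|\le CD^{19/20}n+o(n).\tag{8}$$

*Localising the large coordinates.* Fix one value of $b$. Let $B$ be the set of low vertices with $|\nu_v-b_v|>D^{1/4}$, so that $|B|\le4D^{1/2}n$. Using distances in the subgraph of low vertices, put
$$\chi_v=(1-\operatorname{dist}(v,B)/k)_+,\qquad\Lambda=\{v\text{ low}:\operatorname{dist}(v,B)\le k\}.$$
Then $|\Lambda|\le4D^{1/2}\Delta^{k+1}n\le D^{1/4}n$.

The $\mathbb Q$-mass of graphs in which some $\alpha n$ vertices span at least $(1+\frac1{5k})\alpha n$ edges is at most
$$(e/\alpha)^{\alpha n}(C\alpha)^{(1+1/(5k))\alpha n}.$$
For $D^3\le\alpha\le D^{1/4}$ this is at most $(CL^{-1/2})^{\alpha n}$. We exclude these graphs, which form a negligible set.

A maximal subset $S\subseteq\Lambda$ spanning at least $(1+\frac1{5k})|S|$ edges then has fewer than $D^3n$ vertices. Let $X$ consist of $S$, the vertices that are not low, and the vertices on cycles of length at most $k+2$. Then $\sum_{v\in X}(1+\deg v)\le D^2n$, and Lemma 10 applies to $\Lambda\setminus X$.

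Set $z=\nu-b$ off $X$ and $z=0$ on $X$. Replacing $\nu$ by $b+z$ changes $\mathcal B$ by $O(D^2n)$. It also changes the gradients off $X$ by $O(D^2n)$ in total. Let $Q_t=-\nabla^2\mathcal B(b+tz)$. By (7),
$$\mathcal B(b+z)=n\Phi_s-\int_0^1(1-t)Q_t(z,z)\,dt+o(n).\tag{9}$$
Split $Q_t(z,z)=Q_t(z,\chi^2z)+Q_t(z,y)$, where $y=(1-\chi^2)z$.

*The first term.* The functional $\mathcal B$ is concave in the coordinates of any induced forest. Indeed, $J(b_u,b_v)+H(b_v)$ is a partial maximum of a linear term plus a conditional entropy, so it is jointly concave. Root the forest and pair each child's entropy with its parent edge. Edges leaving the forest are concave in their one varying argument, by the same formula.

Let $A_{uv}$ be the bounded off-diagonal block of $Q_t$ contributed by the edge $uv$. For any scalar function $a$ on the vertices, the IMS localisation identity reads
$$Q_t(z,a^2z)=Q_t(az,az)+\sum_{uv}(a_u-a_v)^2\,z_u^\top A_{uv}z_v .$$
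Apply it with $a=\chi\cos\theta$ and with $a=\chi\sin\theta$. In both cases $az$ is supported on an induced forest, so $Q_t(az,az)\ge0$.

Every subgraph of $\Lambda\setminus X$ has average degree below $3$, so its edges can be oriented with out-degree at most $2$. For an edge $u\to v$, use $2|z_u||z_v|\le\sqrt\Delta|z_u|^2+|z_v|^2/\sqrt\Delta$. This gives
$$Q_t(z,\chi^2z)\ge-C\sqrt\Delta\,k^{-2}Dn.$$

*The second term.* We have $|y_v|\le D^{1/4}$ for every $v$. The third-derivative bounds show that $Q_t(z,y)$ varies with $t$ by at most $CD^{1/4}D^{19/20}n$. Its integral over $t\in[0,1]$ is $\langle\nabla\mathcal B(b)-\nabla\mathcal B(b+z),y\rangle$. By (7) and (8), this obeys the same bound up to $o(n)$.

Substituting in (9),
$$\frac{\mathcal B(\nu)}n\le\Phi_s+\frac{CD(\log L)^2}{L^{3/2}}+CD^{6/5}+o(1)\le\Phi_s+\frac{\varphi(D)}2.\qquad∎$$

*Proof of Proposition 8.* Let $S$ be the set in question, assumed nonempty. Draw $x$ from $w$ restricted to $S$ and normalised. Draw $X\sim\mathsf P(x,\cdot)$, with the parameter $\varepsilon$ of Lemma 4 small in terms of $D$. By stationarity, the law of $X$ is at most $w/w(S)$.

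We use the pinning argument of [13, 17]. Let $K=\lfloor\sqrt n\rfloor$. By the chain rule, conditioning on some set of fewer than $K$ coordinates makes the average pairwise mutual information of $X$ at most $(\log q)/K$. Hence there is an event of probability at least $q^{-K}/4$ on which this average is at most $2(\log q)/K$.

Condition on that event, and let $\nu'=\mathbb EX$ and $\nu=\mathbb E\,m(x)$. Lemma 9 gives $\log w(S)\le\mathcal B(\nu')+2\varepsilon n$.

The exponential bound in Lemma 4(a) survives this conditioning. Applied to the signs of $\nu'-\nu$, it gives $\sum_v|\nu'_v-\nu_v|_1\le2\varepsilon n$. For small $\varepsilon$, continuity and uniform integrability of degrees give $\mathcal B(\nu')\le\mathcal B(\nu)+n\varphi(D)/4$. Now apply Lemma 11. ∎

## 7. Fresh edges create a barrier

**Proposition 12.** *For every small enough $\delta>0$ there is $a_*>0$ with the following property. For all large $r$ there is a typical set $\mathcal T$ such that, outside a negligible set of $(\sigma,\Gamma_{s_1})$,*
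$$w_{\Gamma_{s_1}}\{x\in\mathcal T:\operatorname{dist}_{s_0}(x,\sigma)\in[3\delta,11\delta]\}\le e^{n(\Phi_{s_1}-a_*)}.$$

*Proof.* Let $\tau=(s_1-s_0)/N$, $t_j=s_0+j\tau$ and $w_j=w_{\Gamma_{t_j}}$. Use the shrinking intervals $I_j=[2\delta+j\delta/N,\ 12\delta-j\delta/N]$.

Let $\mathsf H(j,a)$ be the following assertion: for all large $r$ there is a typical set $\mathcal T_j$ at time $t_j$ such that, outside a negligible set,
$$w_j\{x\in\mathcal T_j:\operatorname{dist}_{s_0}(x,\sigma)\in I_j\}\le e^{n(\Psi_j+a)}.$$
Put $D_0=(12\delta)^2$. Proposition 8, applied to $q!$ balls, gives $\mathsf H(0,2\varphi(D_0))$. Take $D_*$ from Lemma 5, and let $c_2=c_1/10$.

**Claim.** *Fix $0<D\le D_0$, and let $\tau$ be small in terms of $D$. Then $\mathsf H(j,a)$ implies*
$$\mathsf H\big(j+1,\ \max\{a-c_2D\tau,\ 2\varphi(D)\}\big).$$
*If $D\le D_*$, it implies $\mathsf H(j+1,a-c_2D\tau)$.*

*Proof of the claim.* There are $k=\tau n/2+O(1)$ new edges. The functions $p_x$ and the kernel $\mathsf P$ refer to time $t_j$. Put $\varepsilon=c_1D/8$. By rescaling, choose $\mathsf P$ so that Lemma 4(a) has accuracy $\varepsilon$ for the uniformly bounded arrays below. The rate $c_\varepsilon$ does not depend on $\tau$, so we may assume $\tau\ll c_\varepsilon$.

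Shrink $\mathcal T_j$ so that the preceding lemmas apply. Choose $\mathcal T_{j+1}$ so small that its members lie in $\mathcal T_j$ at time $t_j$ and satisfy Lemma 4(b) with target $\mathcal T_j$. Call a colouring with the properties in Lemma 4(b) a *companion* of $x$.

Extend the planted measure by drawing $y\sim\mathsf P(\sigma,\cdot)$. By reversibility, the joint measure is
$$\mathbb Q(y,\Gamma_{t_j})\,\mathsf P(y,\sigma)\prod_{uv\text{ new}}\frac{\psi(\sigma_u,\sigma_v)}{n^2}.\tag{10}$$
It suffices to bound the failure of the conclusion when $\sigma\in\mathcal T_{j+1}$ and $y$ is a companion of $\sigma$. This costs only a factor $2$. Put
$$\mathcal A=\{x\in\mathcal T_j:\operatorname{dist}_{s_0}(x,y)\in I_j\},\qquad\mathcal A'=\{x\in\mathcal T_{j+1}:\operatorname{dist}_{s_0}(x,\sigma)\in I_{j+1}\}.$$
Every member of $\mathcal A'$, and each of its companions, lies in $\mathcal A$. By (10) and $\mathsf H(j,a)$, we may assume $W:=w_j(\mathcal A)\le e^{n(\Psi_j+a)}$. We split $\mathcal A'$ into three parts.

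*Near colourings* are those with $\operatorname{dist}_{t_j}(x,y)^2\le D$. By Proposition 8 and Lemma 3, their $w_{j+1}$-weight is at most
$$q!\,e^{n(\Phi_{t_j}+\varphi(D)+C\tau)}\le\tfrac12e^{n(\Psi_{j+1}+2\varphi(D))}.$$
If $D\le D_*$, there are none, by Lemma 5.

*Biased colourings* are those with
$$\operatorname{avg}\big[(\psi(x_u,x_v)-p_x)\sqrt{p_y/p_x}\,\big]>2\varepsilon .$$
If $x'$ is a companion of such an $x$, replacing $p_x$ by $p_{x'}$ changes this average by $o(1)$. So $x$ lies in a set of $\mathsf P(x',\cdot)$-probability at most $e^{-c_\varepsilon n}$.

Sum the identity $w_j(x)\mathsf P(x,x')=w_j(x')\mathsf P(x',x)$ over these pairs. It shows that the biased members of $\mathcal A'$ have $w_j$-weight at most $2e^{-c_\varepsilon n}W$. Their $w_{j+1}$-weight is at most $e^{-c_\varepsilon n/2}W$.

*The remaining colourings.* On the tree, the time-$t_j$ beliefs at the ends of a new edge have law $\psi(h,h')\,d\pi_{t_j}d\pi_{t_j}$. Thus every $x\in\mathcal T_{j+1}$ satisfies
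$$\sum_{uv\text{ new}}\log p_x(u,v)=kE_{t_j}+o(n).$$
The same holds for $y$, whose beliefs are within $o(1)$ of those of $\sigma$. The remaining weight is therefore at most $e^{kE_{t_j}+o(n)}Y$, where
$$Y=\sum_xw_j(x)\prod_{uv\text{ new}}\frac{\psi(x_u,x_v)}{\sqrt{p_x(u,v)p_y(u,v)}}.$$
Here the sum runs over all $x\in\mathcal A$ that are neither near nor biased. This index set depends only on $(y,\Gamma_{t_j})$.

Integrating over the new edges in (10) replaces the product by $g(\sigma,x)^k$, where
$$g(\sigma,x)=\operatorname{avg}\frac{\psi(\sigma_u,\sigma_v)\psi(x_u,x_v)}{\sqrt{p_xp_y}}\le C.$$
Fix $x$ and draw $\sigma\sim\mathsf P(y,\cdot)$. Except with probability $e^{-c_\varepsilon n}$,
$$g(\sigma,x)\le\operatorname{avg}\big[\psi(x_u,x_v)\sqrt{p_y/p_x}\,\big]+\varepsilon\le\operatorname{avg}\sqrt{p_xp_y}+3\varepsilon\le1-c_1D/2 .$$
The three inequalities use Lemma 4(a), the absence of bias, and Lemma 6.

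Given $(y,\Gamma_{t_j})$, the integral of $Y$ is thus at most
$$(e^{-c_1Dk/2}+C^ke^{-c_\varepsilon n})W\le2e^{-c_1Dk/2}W.$$
By Markov's inequality, $Y\le e^{-c_1Dk/4}W$ outside a negligible set. Adding the three parts proves the claim.

**Iteration.** Let $D_i=2^{-i}D_0$. Using the claim with $D=D_i$, we lower $a$ from $2\varphi(D_{i-1})$ to $2\varphi(D_i)$ in time at most
$$\tau+\frac{4}{c_2\log^{5/4}(1/D_{i-1})}.$$
For small $\delta$, the second terms sum over all $i\ge1$ to less than $(s_1-s_0)/4$.

Choose $i$ with $D_i\le D_*$ and $2\varphi(D_i)\le c_2D_i(s_1-s_0)/4$. Then choose $\tau$ small enough for $D_1,\dots,D_i$, and with $i\tau<(s_1-s_0)/4$. We reach $a=2\varphi(D_i)$ within the first half of the time interval.

For the remaining steps, use the second form of the claim with $D=D_i$. We end with $a\le-c_2D_i(s_1-s_0)/4$. For small $\tau$, Lemma 3 lets us replace $\Psi_N$ by $\Phi_{s_1}$ at the cost of half this margin. ∎

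## 8. Proof of Theorem 1

We return to the original parameter $\lambda_0$ and its interaction $\psi_0$. Choose $d^+>d$ at which $n^{-1}\log Z\to0$ in probability. Let $G$ consist of the first $M$ edges of a graph $G^+$ with $\lfloor d^+n/2\rfloor$ edges.

By (1), $\mathbb E[Z_{G^+}\mid G]\le Z_G$. Apply Markov's inequality and condition on $G^+$ being simple. This gives
$$Z_{G(n,M)}\ge e^{-o(n)}\quad\text{with high probability.}\tag{11}$$
By Markov's inequality again, every negligible set has exponentially small $\mu_G$-mass with high probability. This is the transfer principle of [1, 2].

**Lemma 13.** *For every $\kappa>0$ there is $c>0$ such that, with high probability, every Hamming ball of radius $(1-1/q-\kappa)n$ has $\mu_G$-mass at most $e^{-cn}$.*

*Proof.* We first show that $\{Z_{G^+}>e^{an}\}$ is negligible for each $a>0$. Let $\tilde Z\ge Z_{G^+}$ be the partition function with $\psi_0+\eta$ in place of $\psi_0$. Take $\eta>0$ so small that $\mathbb E\tilde Z\le e^{an/4}$.

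With $\mathbb P$-probability bounded below, both $Z_{G^+}\ge e^{-o(n)}$ and $\tilde Z\le e^{an/2}$. Hence $\mathbb Q(\tilde Z\le e^{an/2})\ge e^{-o(n)}$.

Under the planted measure with normalised edge laws, $n^{-1}\log\tilde Z$ concentrates exponentially. Indeed, $\log\tilde Z$ has bounded differences in the edges, and recolouring one vertex of a nearly balanced colouring changes its conditional mean by $O(1)$. The point of concentration must be at most $a/2+o(1)$. This proves the assertion.

Now suppose the lemma fails. Call $x$ *balanced* if its colour frequencies are within $\eta'$ of uniform. The other colourings form a negligible set. By (11), for every $\varepsilon>0$ the following has probability bounded below along a subsequence: there is a centre $x^*=x^*(G)$ whose ball contains balanced colourings of total weight at least $e^{-\varepsilon n}$.

For such a colouring $x$, let $R_{ab}$ be the joint colour frequencies of $(x,x^*)$, and let $p_b=\sum_aR_{ab}$. An edge planted from $x$ is monochromatic under $x^*$ with probability
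$$\frac1{z(x)}\Big(\sum_bp_b^2-\lambda_0q\sum_{a,b}(R_{ab}-p_b/q)^2\Big)\le\sum_bp_b^2-\lambda_0\kappa^2+O(\eta').$$

Let $\mathcal E$ be the event that $x^*$ exists and that the fraction of edges of $G^+\setminus G$ monochromatic under $x^*$ is at most $\sum_bp_b^2-\lambda_0\kappa^2/2$. For small $\eta'$, the last display gives $\mathbb Q(\mathcal E)\ge e^{-(2\varepsilon+O(\eta'))n}$.

Hoeffding's inequality gives $\mathbb P(\mathcal E)\le e^{-2an}$, with $a>0$ independent of $\varepsilon$ and $\eta'$. Thus $\mathbb Q(\mathcal E)\le e^{-an}+\mathbb Q(Z_{G^+}>e^{an})$. For small $\varepsilon$ and $\eta'$, these bounds contradict each other. ∎

### Part (a)

Take $\lambda,s_0,s_1$ as in Sections 3 and 4. Form $\Gamma=\Gamma_{s_1}$ from the first $\lfloor s_1n/2\rfloor$ edges of $G$, replacing each by a fresh uniform pair with probability $1-\lambda/\lambda_0$. Since $z(x)\le1$,
$$\tfrac\lambda{\lambda_0}\psi_0+(1-\tfrac\lambda{\lambda_0})z(x)\le\psi .$$
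So the image of the planted measure of $(x,G)$ is dominated by the planted measure of $(x,\Gamma)$ with parameter $\lambda$. Negligible events for the latter are negligible for the former.

Fix a small $\delta$, and take $a_*$, $r$ and $\mathcal T$ from Proposition 12. Call $\sigma\in\mathcal T$ *good* if it satisfies the bound of that proposition and also
$$w_\Gamma\{x\in\mathcal T:\operatorname{dist}_{s_0}(x,\sigma)<\delta\}\ge e^{n(\Phi_{s_1}-a_*/2)}.$$
By Proposition 7 and Lemma 5, the second condition also fails only on a negligible set. By (11), with high probability the good colourings have $\mu_G$-mass $1-e^{-\Omega(n)}$. This is (S1).

Two good colourings cannot have $\operatorname{dist}_{s_0}$ in $[4\delta,10\delta]$. Otherwise the heavy ball around one would lie in the light annulus around the other.

Since $\pi_{s_0}$ is nontrivial and symmetric, for small $\delta$ every typical $x$ satisfies $\|m_{s_0}(x)-\Pi m_{s_0}(x)\|>25\delta$ for all $\Pi\ne\mathrm{Id}$. Hence good $x,y$ also satisfy
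$$\|m_{s_0}(x)-m_{s_0}(y)\|\notin[4\delta,10\delta].$$
Being within $4\delta$ in this norm is therefore an equivalence relation on good colourings. Its classes are our clusters.

For (S3), choose $\Delta$ so that all but $\delta^2n$ vertices have an $r$-ball with degrees at most $\Delta$. Recolouring one vertex affects the beliefs of at most $\Delta^{r+1}$ such vertices. So a change of $10\delta$ in the beliefs requires recolouring $\Omega(n)$ vertices.

For (S4), let $R(h)=\arg\max_a(h(a)+t_a)$, with small generic constants $t_a$. Then $R$ is continuous $\pi_{s_0}$-almost everywhere, and $\int h(R(h))\,d\pi_{s_0}\ge1/q+3\kappa$ for some $\kappa>0$. Both $R$ and $\kappa$ can be fixed before $\delta$.

A typical $x$ agrees with $R(m_{s_0}(x))$ on at least $(1/q+2\kappa)n$ vertices. For small $\delta$, the rounded beliefs of two members of a cluster differ on at most $\kappa n$ vertices. So each cluster lies in a ball of radius $(1-1/q-\kappa)n$, which is (S4). Lemma 13 then gives (S2). ∎

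### Part (b)

Fix $c>0$. By non-reconstruction, choose $r$ so that the largest coordinate of the depth-$r$ posterior on the tree has mean at most $1/q+c/2$. By (11), with high probability a sample $\sigma\sim\mu_G$ lies in any prescribed typical set.

Suppose $\mu_G$ is $c$-shattered. Let $x^*(\sigma)$ be the centre of the ball containing the cluster of $\sigma$, chosen arbitrarily if $\sigma$ is in no cluster. For a large constant $K$, all but $cn/10$ vertices $v$ have an $r$-ball that is a tree with at most $K$ vertices.

For such a $v$, resample the colours at distance less than $r$ from $v$ according to their conditional law, obtaining $\sigma'\sim\mu_G$. By (S1) and (S3), $x^*(\sigma')=x^*(\sigma)$ except with probability $2e^{-cn}$. Therefore
$$\Pr\big(\sigma'_v=x^*(\sigma')_v\big)\le\mathbb E\max_a\Pr(\sigma'_v=a\mid\sigma)+2e^{-cn}.$$
Averaging over $v$, the expected fraction of vertices at which a sample agrees with its centre is at most $1/q+3c/4$. By (S1) and (S4), it is at least $1/q+c-o(1)$. This is a contradiction. ∎
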